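\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\p{\partial}
\def\mR{{\mathbb R}}\def\mZ{{\mathbb Z}}\def\mC{{\mathbb C}}\def\mE{{\mathbb E}}
\def\bP{{\mathbf P}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}\def\cT{{\mathcal T}}
\def\dif{\,{\rm d}}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title[Density of Ancient Navier-Stokes Solutions]{Density of Finite Energy Ancient Solutions for Navier-Stokes Equations in the Whole Space}
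\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Keywords:} Backward Navier-Stokes Equation, Ancient Solution, Bardos-Tartar Conjecture, Stochastic Representation}

\begin{abstract}
We consider the unforced incompressible Navier-Stokes equations in $\mR^d$, $d\geq3$. We prove that every divergence free field in $H^s$ can be approximated in $H^s$ by the value at time zero of a solution which is smooth and has finite energy at every negative time. This settles the whole space version of the Bardos-Tartar conjecture in these dimensions. In particular, there are nonzero smooth finite energy solutions on all of $\mR\times\mR^3$. Moreover, for a dense set of data, the backward Navier-Stokes equation and its stochastic Lagrangian system can be solved for all time in the ill-posed direction.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid which fills $\mR^d$, and on which no force acts, is governed by
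\begin{equation}\label{NS}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\qquad \nabla\cdot u=0,
\end{equation}
with velocity $u$, pressure $p$ and viscosity $\nu>0$. The field $\tilde u_t=-u(-t)$ then solves the backward equation
\begin{equation}\label{Ba}
\p_t\tilde u+(\tilde u\cdot\nabla)\tilde u+\nu\Delta\tilde u+\nabla\tilde p=0,\qquad\nabla\cdot\tilde u=0.
\end{equation}
Following the forward formula of Constantin and Iyer \cite{CI}, Zhang \cite{Zh} showed that a regular solution of (\ref{Ba}) satisfies, for $t\leq T$,
\begin{equation}\label{Rep}
\left\{\begin{aligned}
&X_{t,T}(x)=x+\int_t^T\tilde u_r(X_{t,r}(x))\dif r+\sqrt{2\nu}(B_T-B_t),\\
&\tilde u_t=\bP\,\mE\big[(\nabla^{\rm t}X_{t,T})(\tilde u_T\circ X_{t,T})\big],
\end{aligned}\right.
\end{equation}
where $B$ is a Brownian motion and $\bP$ is the Leray projection. He used this system to construct $\tilde u_t$ from $\tilde u_T$, locally in time, in Sobolev spaces on $\mR^d$.

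Which fields $\tilde u_0$ have such a representation with a large $T$? In terms of (\ref{NS}), which states can a fluid occupy after it has moved freely for a long time? These states are real analytic, so at best they form a dense set. For linear parabolic equations density follows from backward uniqueness by duality. Bardos and Tartar \cite{BT} conjectured in 1973 that it also holds for the two dimensional Navier-Stokes equations. In the periodic case, Constantin, Foias, Kukavica and Majda \cite{CFKM} proved density in a norm weaker than the energy norm (see also \cite{Vu,GT}), and Barnes, Liew and Titi \cite{BLT} recently proved the conjecture.

The method of \cite{CFKM} rests on the enstrophy identity and on gaps in the spectrum of the Stokes operator. Neither is available in $\mR^3$. There is also a more basic difficulty. On a torus, shear flows and Beltrami flows are explicit \emph{ancient} solutions, that is, solutions defined for all negative times. In $\mR^3$ these flows have infinite energy, and to our knowledge no nonzero smooth ancient solution of finite energy was known.

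In this paper we show that such solutions exist and are dense. Let $d\geq3$, $s\geq 0$ and $\eta>0$, and let $v\in H^s(\mR^d)$ be divergence free. Theorem \ref{Main} provides a solution of (\ref{NS}) with
\begin{equation}\label{Res}
u\in C^\infty\big((-\infty,0];H^j(\mR^d)\big)\ \text{ for all }j,\qquad \|u(0)-v\|_{H^s}<\eta .
\end{equation}
No smallness or symmetry is required of $v$.

The proof has three ingredients. First, a shear flow of high frequency $N$ is very large in the past, and it is unstable. Its unstable waves decay doubly exponentially backward in time, so a profile $b(x)$ can be stored in their amplitude. When viscosity finally destroys the shear flow and the waves, their Reynolds stress leaves behind the field $\bP(\p_3(b^2)e_3)$. Fields of this form in turn generate all others.

Second, the shear flow has to be given finite energy. To store the profile for a time $T$ one needs a Reynolds number $\Lambda=e^{N^2T}$, and errors are then amplified by $e^{C\Lambda}$. A plain cut-off would have to be placed at a distance $e^{C\Lambda}$, and would contain too much energy to be dissipated in a fixed time. We construct a cut-off at distance $\Lambda^{12}$ whose error is only $e^{-\Lambda^2}$, and we construct the waves to the same accuracy.

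Third, even this flow needs a time proportional to $T$ to lose its energy. Thus the construction does not approximate $v$ directly. It shows that a state reached after time $\tau$ can be approximated by states reached after time $(1+\frac1{200d})\tau$. Since the factor does not depend on the state, this step can be iterated.

Several ideas are taken from earlier work. The instability of the sinusoidal shear flow is due to Meshalkin and Sinai \cite{MS}, and the use of a conserved indefinite form to split the dynamics is standard \cite{LZ}. The passage from linear to nonlinear waves follows the scheme of Guo and Strauss \cite{GS} and Grenier \cite{Gr}. Large solutions which vary slowly and analytically in one direction were constructed by Chemin, Gallagher and Paicu \cite{CGP}. The creation of low modes by decaying high modes is the mechanism of Bourgain and Pavlovi\'c \cite{BP}. It was developed by Coiculescu and Palasek \cite{CP} and by Palasek \cite{Pa}, who used it to approximate a prescribed periodic shear flow. A related idea appears in the control theory of Agrachev and Sarychev \cite{AS}. In \cite{BP,CP,Pa} a mode of frequency $N$ acts within a time of order $N^{-2}$, whereas here its action must be delayed by a time of order one.

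Section 2 introduces a two-scale form of the equations and two stability estimates. The finite energy shear flow is built in Section 3. Section 4 computes the field left behind by decaying oscillations, and Section 5 constructs the unstable waves. The main theorem and its consequences for (\ref{Ba}) and (\ref{Rep}) are proved in Section 6.

\section{Two-Scale Navier-Stokes Equations}

We fix $d\geq3$ and an integer $s\geq d+2$. Replacing $u$ by $\nu^{-1}u(t/\nu)$, we take $\nu=1$. Let $H^s_\sigma$ be the space of real divergence free fields in $H^s(\mR^d)$, and $H^\infty=\bigcap_jH^j$. The symbol of $\bP$ is $\bP(\xi)=I-\xi\otimes\xi/|\xi|^2$, with $\bP(0)=I$. We write $\dv(u\otimes v)=\sum_i\p_i(u_iv)$ and $t_+=\max(t,0)$.

The following facts are classical (cf. \cite{MB}). For $a>d/2+1$, equation (\ref{NS}) is locally well posed in $H^a_\sigma$, and the solution is smooth with values in $H^\infty$ after the initial time. Denote the solution map by $S_t$. The set $\cD_\tau$ of those $v\in H^s_\sigma$ whose solution exists on $[0,\tau]$ is open, and $S_\tau:\cD_\tau\to H^s_\sigma$ is continuous. Moreover,
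\begin{equation}\label{Ser}
\frac{\rm d}{{\rm d}t}\|u\|_{H^j}^2+\|\nabla u\|_{H^j}^2\leq C_j\|u\|_{L^\infty}^2\|u\|_{H^j}^2 ,
\end{equation}
so a solution continues as long as it belongs to $L^2_tL^\infty_x$.

For $f=\int\hat f(k)e^{ik\cdot x}\dif k$, put $\<k\>=(1+|k|^2)^{1/2}$ and
$$
\|f\|_{\cA^j}=\int\<k\>^j|\hat f(k)|\dif k,\qquad \|f\|_*=\|f\|_{\cA^{-1}}+\|f\|_{H^{-1}} .
$$
The norm $\cA^{-1}$ is the inhomogeneous form of the one used by Lei and Lin \cite{LL}.

\begin{lemma}\label{Stab}
Let $v\in\cD_\tau$ and $\eta>0$. There is $\kappa>0$ with the following property. Let $t_*\in[0,\kappa]$ and $u_*\in H^s_\sigma$, and let $\bar u\in C^1([t_*,\tau];H^s_\sigma)$ solve
$\p_t\bar u-\Delta\bar u+\bP\dv(\bar u\otimes\bar u)=\bP\dv E$.
Suppose that the quantities
\begin{gather*}
\|u_*-\bar u(t_*)-v\|_*,\qquad \|E\|_{L^1(t_*,\tau;\cA^0\cap L^2)},\\
\|\bar u\|_{L^2(t_*,\tau;\cA^0)},\qquad \|\bar u\|_{L^2(\tau/2,\tau;L^2)}
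\end{gather*}
are at most $\kappa$. Then the solution of (\ref{NS}) with $u(t_*)=u_*$ exists on $[t_*,\tau]$, and $\|u(\tau)-S_\tau v\|_{H^s}<\eta$.
\end{lemma}

\begin{proof}
Constants depend only on $v$ and $\tau$. Put $v_t=S_{t-t_*}v$ and $w=u-\bar u-v_t$. Then $\p_tw-\Delta w=-\bP\dv F$, where
$$
F=(E+\bar u\otimes v_t+v_t\otimes\bar u)+w\otimes(\bar u+v_t)+(\bar u+v_t)\otimes w+w\otimes w .
$$
Let $f(t)$ be the norm of the first bracket in $\cA^0\cap L^2$, and $a(t)=\|\bar u+v_t\|_{\cA^0}$. Then $\int f\leq C\kappa$ and $\int a^2\leq C$. The Fourier transform of the equation gives
$$
\frac{\rm d}{{\rm d}t}\|w\|_{\cA^{-1}}+\|w\|_{\cA^1}\leq\|w\|_{\cA^{-1}}+f+2a\|w\|_{\cA^0}+\|w\|_{\cA^0}^2 .
$$
We have $\|w\|_{\cA^0}^2\leq\|w\|_{\cA^{-1}}\|w\|_{\cA^1}$. So, while $\|w\|_{\cA^{-1}}\leq\frac14$, the last two terms are at most $\frac12\|w\|_{\cA^1}+4a^2\|w\|_{\cA^{-1}}$. For small $\kappa$, Gronwall's inequality and continuity yield
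$$
\|w\|_{L^\infty_t\cA^{-1}}+\|w\|_{L^1_t\cA^1}+\|w\|_{L^2_t\cA^0}\leq C\kappa .
$$
Thus $\|u\|_{L^2_tL^\infty_x}\leq C$, and $u$ exists up to time $\tau$. Next,
$$
\frac12\frac{\rm d}{{\rm d}t}\|w\|_{H^{-1}}^2+\|w\|_{L^2}^2\leq\|w\|^2_{H^{-1}}+\big(f+(2a+\|w\|_{\cA^0})\|w\|_{L^2}\big)\|w\|_{H^{-1}},
$$
which gives $\|w\|_{L^2_tL^2_x}\leq C\kappa$. Hence $\|u-v_t\|_{L^2}\leq C\kappa$ at some time in $(\tau/2,3\tau/4)$. By the energy estimate for the difference of two solutions, the same holds at time $\tau$. Applying (\ref{Ser}) successively for $j=0,\dots,s+1$, each time from a later instant, we see that $u(\tau)$ and $v_\tau$ are bounded in $H^{s+1}$. We conclude by interpolation, since $S_{\tau-t_*}v\to S_\tau v$ as $t_*\to0$.
\end{proof}

We now add a fast variable $y$ in the torus
$$
Y=(\mR/\tfrac{10\pi}3\mZ)\times(\mR/4\pi\mZ)\times(\mR/2\pi\mZ)^{d-2}.
$$
Its frequencies are $n\in\frac35\mZ\times\frac12\mZ\times\mZ^{d-2}$, so $|n|\geq\frac12$ if $n\neq0$. We write
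$$
F(x,y)=\sum_n\int\hat F(k,n)e^{i(k\cdot x+n\cdot y)}\dif k,
$$
and denote the average in $y$ by $\<F\>_Y$. The norm of $\cH^j=H^j(\mR^d\times Y)$ is $\|\cdot\|_j$, and $\cA^j$ is defined as before with the weight $\<(k,n)\>^j$. Note that $\cH^s\subset\cA^1$.

For $0\leq\eps\leq1$, let $\nabla_\eps=\nabla_y+\eps\nabla_x$, and let $\dv_\eps$, $\Delta_\eps$, $\bP_\eps$ be the corresponding operators. Thus $\bP_\eps$ has symbol $\bP(n+\eps k)$. A field $U$ is called solenoidal if $\dv_\eps U=0$. The two-scale equation for solenoidal fields is
\begin{equation}\label{NSe}
\cN_\eps(U):=\p_tU-\Delta_\eps U+\bP_\eps\dv_\eps(U\otimes U)=0 .
\end{equation}
We shall always have $\eps=0$ or $\eps=1/N$. In the second case put $F^\sharp(x)=F(x,Nx)$. The map $F\mapsto F^\sharp$ sends $\cH^s$ into $H^a$ for $a<s-d/2$. Hence, if $U\in C_t\cH^s$ solves (\ref{NSe}), then
\begin{equation}\label{Phys}
u(t)=N\,U^\sharp(N^2t)
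\end{equation}
is a strong solution of (\ref{NS}), and lies in $H^\infty$ after its initial time.

\begin{lemma}
The following hold with constants independent of $\eps$.

(i) We have $\|F^\sharp\|_{\cA^0}\leq\|F\|_{\cA^0}$ and $\|F^\sharp\|_{L^2}\leq C\|F\|_s$. If $\<F\>_Y=0$, then
\begin{equation}\label{Tr}
\|NF^\sharp\|_*\leq C\|F\|_s,\qquad \|(\bP_\eps-\bP_0)F\|_j\leq C\eps\|F\|_{j+1}.
\end{equation}

(ii) Let $j\geq s$. Let $V\in C_b^{j+1}$ and $\Psi\in\cH^{j+1}$ be solenoidal, with $G=\cN_\eps(V+\Psi)\in\cH^j$, all locally bounded in time. Then the equation $\cN_\eps(V+\Psi+Z)=0$ is locally well posed for solenoidal $Z\in\cH^j$. The solution continues while $\|Z\|_j$ is bounded, and
\begin{equation}\label{En}
\frac{\rm d}{{\rm d}t}\|Z\|_j\leq C\big(\|V\|_{C^{j+1}_b}+\|\Psi\|_{j+1}+\|Z\|_j\big)\|Z\|_j+\|G\|_j .
\end{equation}
If $\eps=0$ and $\<Z\>_Y=0$, one may add $-\frac14\|Z\|_j$ to the right side.
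\end{lemma}

\begin{proof}
Part (i) follows by summing over $n$, since for $n\neq0$
$$
N\<k+Nn\>^{-1}\leq C\<k\>,\qquad |\bP(n+\eps k)-\bP(n)|\leq C\eps|k| .
$$
In (ii) the equation reads
\begin{equation}\label{Zeq}
\p_tZ-\Delta_\eps Z+\bP_\eps\big[(V+\Psi+Z)\cdot\nabla_\eps Z+Z\cdot\nabla_\eps(V+\Psi)\big]=-G .
\end{equation}
For solenoidal $U$, the operator $U\cdot\nabla_\eps$ is differentiation along the divergence free field $(\eps U,U)$ on $\mR^d\times Y$. Also $\Delta_\eps\leq0$, the projection $\bP_\eps$ is orthogonal and commutes with derivatives, and $\cH^j\subset C^1_b$. So the energy method for the Euler equations \cite[Chapter 3]{MB} applies without change. The last assertion is Poincar\'e's inequality on $Y$.
\end{proof}

\section{A Shear Flow with Finite Energy}

Write $z=y_2$. For $M\geq1$, the shear flow
$$
V_M(t,z)=e^{-t}\sin z\;e_1+Me^{-t/4}\sin(z/2)\,e_3
$$
solves (\ref{NSe}) for every $\eps$. In this section we localize it in $x$. Fix $\tau>0$, let $\eps=1/N$, and set
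\begin{gather*}
\theta=\frac1{100d},\qquad t_N=-\theta N^2\tau,\qquad I_N=[t_N,N^2\tau],\\
\Lambda=e^{-t_N},\qquad J=\lceil\Lambda^2\rceil,\qquad r=\Lambda^{-10},\qquad\mu=r/J .
\end{gather*}
From now on $N$ is large. Constants may depend on $M$ and $\tau$, but never on $N$. Note that $|I_N|\leq C\log\Lambda$.

Choose $\chi$ such that $\hat\chi$ is smooth, even, nonnegative, supported in the unit ball and of integral one. Then $|\chi|\leq\chi(0)=1$. Put $\chi_\mu(x)=\chi(\mu x)$.

A field which depends on $y$ only through $z$ has fast frequencies $ne_2$ with $n\in\frac12\mZ$. For such a field and $p=1,2$, define
$$
|U|_p=\sum_nm_n\Big\|\sup_{t\in I_N}e^{t_+/5}|\hat U(t,k,n)|\Big\|_{L^p_k},
$$
where $m_0=r^{-1/2}$ and $m_n=\<n\>^{s+1}$ for $n\neq0$.

\begin{proposition}\label{Car}
There are a smooth real solenoidal field $\bar U(t,x,z)$, $t\in I_N$, with Fourier support in $\{|k|\leq r,\ |n|\leq J\}$, and a tensor field $\cE$, such that $\cN_\eps(\bar U)=\bP_\eps\dv_\eps\cE$ and
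\begin{gather}
|\bar U-\chi_\mu V_M|_1\leq C\Lambda^{-2},\qquad \sup_{t\in I_N}\big(\|\cE\|_{\cA^0}+\|\cE\|_{s+1}\big)\leq e^{-J},\label{C1}\\
\|\bar U(t)\|_{\cA^{s+1}}\leq C(e^{-t}+e^{-t/5}),\quad t\in I_N,\label{C2}\\
\|\bar U(t)\|_s\leq Ce^{-N^2\tau/30},\quad N^2\tau/2\leq t\leq N^2\tau.\label{C3}
\end{gather}
\end{proposition}

\begin{proof}
Write $\xi=ne_2+\eps k$. For solenoidal $U,U'$, define
$$
\widehat{\cB(U,U')}(t,k,n)=-\int_{a_n}^te^{-(t-t')|\xi|^2}\bP(\xi)\,\widehat{U\cdot\nabla_\eps U'}(t',k,n)\dif t',
$$
where $a_n=t_N$ for $n\neq0$ and $a_0=N^2\tau$. Thus the mean flow, on which viscosity has almost no effect, is integrated from the final time. We claim that, if $U$, $U'$ and $U\otimes U'$ have Fourier support in $\{|k|\leq r\}$, then
\begin{equation}\label{Bil}
|\cB(U,U')|_p\leq Cr^{1/2}(\log\Lambda)\,|U|_1|U'|_p,\qquad p=1,2 .
\end{equation}

Let $\xi'=n'e_2+\eps k'$ be a frequency of $U$, and $\hat U$ its coefficient. Since $\hat U\cdot\xi'=0$, its contribution to the output frequency $\xi$ carries the factor $\hat U\cdot\xi$. There are three cases.
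\begin{itemize}
\item If $n\neq0$ and $n'\neq0$, then $|\hat U\cdot\xi|=|\hat U\cdot(\xi-\frac n{n'}\xi')|\leq4r|n||\hat U|$.
\item If $n\neq0$ and $n'=0$, then $|\hat U\cdot\xi|\leq2r^{1/2}|n|\,m_0|\hat U|$.
\item If $n=0$, then $m_0|\hat U\cdot\xi|\leq r^{1/2}|\hat U|$.
\end{itemize}
In each case $m_n|\hat U\cdot\xi|\leq Cr^{1/2}\<n\>m_{n'}m_{n-n'}|\hat U|$. For $n\neq0$ we have $|\xi|^2-\frac15\geq n^2/10$, and for $n=0$ we have $|\xi|^2|I_N|\leq1$. Therefore
$$
\Big|\int_{a_n}^te^{-(t-t')|\xi|^2}e^{-2t'_+/5}\dif t'\Big|\leq C(\log\Lambda)\<n\>^{-2}e^{-t_+/5},
$$
and (\ref{Bil}) follows from Young's inequality.

Now put
$$
U^{(1)}=e^{t\Delta_\eps}\bP_\eps\big(\chi_\mu V_M(0)\big),\qquad U^{(j)}=\sum_{l=1}^{j-1}\cB(U^{(l)},U^{(j-l)}),\quad 2\leq j\leq J .
$$
The field $U^{(j)}$ is real and solenoidal, with Fourier support in $\{|k|\leq j\mu,\ |n|\leq j\}$. In particular $U^{(1)}$ is defined for negative $t$ as well. On its support $|\xi|^2=n^2+O(\mu)$ and $\bP(\xi)=\bP(e_2)+O(\mu)$. Hence
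$$
|U^{(1)}-\chi_\mu V_M|_1\leq C\mu\Lambda\log\Lambda,\qquad|U^{(1)}|_1\leq C\Lambda,\qquad|U^{(1)}|_2\leq C\Lambda\mu^{-d/2}.
$$
The term $U^{(j)}$ is a sum of at most $4^{j-1}$ iterated products. So (\ref{Bil}) gives
$$
|U^{(j)}|_p\leq(Cr^{1/2}\Lambda\log\Lambda)^{j-1}|U^{(1)}|_p\leq\Lambda^{-3(j-1)}|U^{(1)}|_p .
$$
Define
$$
\bar U=\sum_{j\leq J}U^{(j)},\qquad\cE=\sum_{j,l\leq J,\ j+l>J}U^{(j)}\otimes U^{(l)}.
$$
Then $\cN_\eps(\bar U)=\bP_\eps\dv_\eps\cE$. Both norms of $\cE$ are at most $CJ^2\Lambda^2\mu^{-d/2}\Lambda^{-3(J-1)}$. This proves (\ref{C1}), and (\ref{C2}) follows. Finally $|\bar U|_2\leq C\Lambda^{1+6d}$, which gives (\ref{C3}) because $(1+6d)\theta-\frac1{10}<-\frac1{30}$.
\end{proof}

\section{Averaging of Fast Oscillations}

In the next lemma, $(V,\bar U,\cE)$ is either $(0,0,0)$ or the triple $(V_M,\bar U,\cE)$ of Section 3. Put
$$
Q(V,\Phi)=V\otimes\Phi+\Phi\otimes V+\Phi\otimes\Phi .
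$$
If $\bar U+\Phi$ solves (\ref{NSe}) with $\eps=1/N$, then averaging in $y$ gives
\begin{equation}\label{Mean}
(\p_t-\eps^2\Delta_x)\,N\<\Phi\>_Y=-\bP\dv\<Q(\bar U,\Phi)+\cE\>_Y .
\end{equation}

\begin{lemma}\label{Av}
Let $V+\Phi^0$ solve (\ref{NSe}) with $\eps=0$ on $[t_0,\infty)$, where $\<\Phi^0\>_Y=0$ and $\|\Phi^0(t)\|_{s+3}\leq Ce^{-t/4}$. Let $\Phi^N(t_0)$ be solenoidal for $\eps=1/N$, and suppose that
$$
\Phi^N(t_0)\to\Phi^0(t_0)\ \text{ in }\cH^s,\qquad N\<\Phi^N(t_0)\>_Y\to v_0\ \text{ in }H^{s-1}.
$$
Assume that
$$
v:=v_0-\bP\dv\int_{t_0}^\infty\<Q(V,\Phi^0)\>_Y\dif t
$$
belongs to $\cD_\tau$. Let $u^N$ be the solution of (\ref{NS}) which equals $N(\bar U+\Phi^N)^\sharp(t_0)$ at time $t_0/N^2$. Then $u^N$ exists up to time $\tau$ for large $N$, and $u^N(\tau)\to S_\tau v$ in $H^s$.
\end{lemma}

\begin{proof}
Fix $t_2>\max(t_0,0)$ and put $\Psi=\bP_\eps\Phi^0$. Then
$$
\cN_\eps(\bar U+\Psi)=\bP_\eps\big[\dv_\eps\cE+(\p_t-\Delta_\eps)\Phi^0+\dv_\eps Q(\bar U,\Psi)\big].
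$$
For each $F\in\cH^j$ we have $\chi_\mu F\to F$ in $\cH^j$. By this, (\ref{Tr}) and (\ref{C1}), the bracket converges in $\cH^s$, boundedly on $[t_0,t_2]$, to
$$
G^0=(\p_t-\Delta_y)\Phi^0+\dv_yQ(V,\Phi^0)\in\cH^{s+1}.
$$
Since $\<G^0\>_Y=0$ and $\bP_0G^0=0$, estimate (\ref{Tr}) gives $\bP_\eps G^0\to0$. Thus $\cN_\eps(\bar U+\Psi)\to0$ in $L^1(t_0,t_2;\cH^s)$. By (\ref{En}), the solution $\bar U+\Phi^N$ of (\ref{NSe}) exists on $[t_0,t_2]$ for large $N$, and $\Phi^N\to\Phi^0$ in $C([t_0,t_2];\cH^s)$.

By (\ref{Mean}), we now have in $H^{s-1}$
$$
N\<\Phi^N(t_2)\>_Y\to v_0-\bP\dv\int_{t_0}^{t_2}\<Q(V,\Phi^0)\>_Y\dif t=v+O(e^{-t_2/2}).
$$
Let $t_*=t_2/N^2$, $\bar u(t)=N\bar U^\sharp(N^2t)$ and $E(t)=N^2\cE^\sharp(N^2t)$. Applying (\ref{Tr}) to $\Phi^N-\<\Phi^N\>_Y$, we obtain
$$
\limsup_{N\to\infty}\|u^N(t_*)-\bar u(t_*)-v\|_*\leq Ce^{-t_2/4}.
$$
By (\ref{C2}), $\|\bar u\|_{L^2(t_*,\tau;\cA^0)}\leq Ce^{-t_2/5}$. These constants do not depend on $t_2$. The other two quantities in Lemma \ref{Stab} tend to zero as $N\to\infty$, by (\ref{C1}) and (\ref{C3}). It remains to apply that lemma, taking first $t_2$ and then $N$ large.
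\end{proof}

Call a real function $b$ on $\mR^d$ \emph{admissible} if $\hat b$ is smooth with compact support and $|\p^\alpha\hat b|\leq C^{1+|\alpha|}(|\alpha|!)^2$ for some $C$ and all $\alpha$. Since there are compactly supported Gevrey mollifiers, admissible functions are dense in every real $H^j$.

\begin{lemma}\label{Sq}
For $e\in\mR^d\setminus\{0\}$, the functions $\p_e(b^2)=e\cdot\nabla(b^2)$ with $b$ admissible are dense in $H^s(\mR^d;\mR)$.
\end{lemma}

\begin{proof}
The symbol of $\p_e$ vanishes on a null set, so it suffices to approximate $\p_eg$ with $g\in C_c^\infty$. Let $\varphi\in C_c^\infty$ equal one on a ball centered at the origin which contains the support of $g$. Let $\varphi_L$ be $\varphi$ stretched by the factor $L\geq1$ in the direction $e$. For $c>\|g\|_{L^\infty}$, the function $b=\varphi_L\sqrt{g+c}$ satisfies $b^2=g+c\varphi_L^2$, and $\|\p_e(\varphi_L^2)\|_{H^s}=O(L^{-1/2})$. Now approximate $b$ in $H^{s+1}$ by admissible functions.
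\end{proof}

\begin{proposition}\label{Pol}
For $v\in\cD_\tau$ and $\eta>0$, there is a scalar $g\in H^s$ such that $\bP(ge_3)\in\cD_\tau$ and $\|S_\tau\bP(ge_3)-S_\tau v\|_{H^s}<\eta$.
\end{proposition}

\begin{proof}
Fix $j\neq3$ and a scalar $h\in H^s$. Put $n=3(e_j-e_3)$, $e=\bP(n)e_3=\frac12(e_j+e_3)$ and $v_0=v-\bP(he)$. By Lemma \ref{Sq}, we can choose an admissible $b$ for which
$$
v'=v_0-\tfrac1{72}\bP(\p_e(b^2)e)
$$
is as close to $v$ as we wish. In particular $v'\in\cD_\tau$. Apply Lemma \ref{Av} with $V=\bar U=0$, $t_0=0$ and
$$
\Phi^0=e^{-18t}b(x)\cos(n\cdot y)\,e,\qquad\Phi^N(0)=\eps v_0+\bP_\eps\big(b(x)\cos(n\cdot y)e_3\big).
$$
Since $\int_0^\infty\<\Phi^0\otimes\Phi^0\>_Y\dif t=\frac1{72}b^2e\otimes e$, we find that
$$
S_\tau\big(v-\bP(he)+\bP(Nb\cos(Nn\cdot x)e_3)\big)\to S_\tau v'.
$$
Thus, at the cost of an arbitrarily small change at time $\tau$, a term $\bP(h(e_j+e_3))$ in the datum can be exchanged for a term $\bP(ge_3)$. Every $v\in H^s_\sigma$ has the form $\bP(h_3e_3)+\sum_{j\neq3}\bP(h_j(e_j+e_3))$, so $d-1$ exchanges finish the proof.
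\end{proof}

\section{Unstable Waves on the Shear Flow}

\subsection{Linear Waves}
For $\xi\in\mC^d$, put $\nabla_\xi=i\xi+e_2\p_z$ and $\Delta_\xi=\nabla_\xi\cdot\nabla_\xi$. These operators act on $4\pi$-periodic functions of $z$, and the dot product is bilinear. Let $\xi_0=\frac35e_1$. On fields $e^{ik\cdot x+3iy_1/5}w(t,z)$, the linearization of (\ref{NSe}) at $V_M$, with a force $F$, is
\begin{equation}\label{Lin}
\p_tw-\Delta_\xi w+ihw+w_2\p_zV_M+\nabla_\xi q=F,\qquad\nabla_\xi\cdot w=0,
\end{equation}
where $\xi=\xi_0+\eps k$ and $h=\xi\cdot V_M$. For $\xi$ near $\xi_0$ and very negative $t$, it is governed by the bounded operator
$$
L=-\tfrac35i\sin z\,(1+\Delta_{\xi_0}^{-1})\quad\text{on }L^2(\mR/4\pi\mZ).
$$
We need a growth rate larger than $\frac14$, that is, more than half of the rate allowed by the energy estimate.

\begin{lemma}\label{Spec}
There are $\sigma_0>\frac14$, a smooth $\phi\neq0$ with $L\phi=\sigma_0\phi$, and an equivalent inner product $(\cdot,\cdot)$ on $L^2$ with the following properties. The orthogonal projection $\Pi$ onto $\mC\phi$ commutes with $L$, and
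$$
\re(L\zeta,\zeta)\leq\tfrac15(\zeta,\zeta)\quad\text{if }\Pi\zeta=0 .
$$
For $|\xi-\xi_0|\leq1$, we have $\re(\Delta_\xi\zeta,\zeta)\leq C(\zeta,\zeta)$ and $\|\Pi\Delta_\xi\|+\|\Delta_\xi\Pi\|\leq C$.
\end{lemma}

\begin{proof}
For $n\in\frac12\mZ$, let
$$
c_n=1-(\tfrac9{25}+n^2)^{-1},\qquad\iota_n={\rm sgn}\,c_n,\qquad\beta_n=\tfrac3{10}|c_nc_{n+1}|^{1/2}.
$$
No $c_n$ vanishes, and $\iota_n=-1$ exactly for $n=0,\pm\frac12$. For $\zeta=\sum\zeta_ne^{inz}$, use the coordinates $p_n=|c_n|^{1/2}\zeta_n$. Then
$$
(Lp)_n=\beta_n\iota_{n+1}p_{n+1}-\beta_{n-1}\iota_{n-1}p_{n-1},
$$
so the blocks $n\in\mZ$ and $n\in\frac12+\mZ$ decouple. On the second block,
$$
\re\<Lp,p\>_{\ell^2}=\sum\beta_n(\iota_{n+1}-\iota_n)\re(p_{n+1}\bar p_n)\leq\beta_{1/2}\|p\|_{\ell^2}^2,
$$
because only $n=\frac12$ and $n=-\frac32$ contribute. Here $\beta_{1/2}^2=\frac9{100}\cdot\frac{39}{61}\cdot\frac{161}{261}<\frac1{25}$.

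Consider the first block. Let $K$ be the compression of $L$ to the indices $n\geq1$, which is real and skew-adjoint, and let $\delta_1$ be the first basis vector. For $\lambda>0$, set
$$
p_0=1,\qquad(p_n)_{n\geq1}=\beta_0(\lambda-K)^{-1}\delta_1,\qquad p_{-n}=(-1)^np_n .
$$
Then $(Lp)_n=\lambda p_n$ for $n\neq0$. The remaining equation $2\beta_0p_1=\lambda$ is
$$
2\beta_0^2\,\<(\lambda^2-K^2)^{-1}\delta_1,\delta_1\>_{\ell^2}=1 .
$$
The left side tends to zero as $\lambda\to\infty$. By Jensen's inequality it is at least $2\beta_0^2/(\lambda^2+\beta_1^2)$. From $c_0=-\frac{16}9$, $c_1=\frac9{34}$ and $c_2=\frac{84}{109}$ we get
$$
2\beta_0^2=\tfrac{36}{425}>0.084,\qquad\tfrac1{16}+\beta_1^2=\tfrac1{16}+\tfrac{1701}{92650}<0.081 .
$$
So there is a root $\sigma_0>\frac14$, with an eigenvector $\phi$ whose coordinates are real. It is smooth, because $(\sigma_0+\frac35i\sin z)\phi=-\frac35i\sin z\,\Delta_{\xi_0}^{-1}\phi$.

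On this block $L$ is skew for the form $\{p,q\}=\sum\iota_np_n\bar q_n$. The vectors $\phi^+=\phi$ and $\phi^-=((-1)^n\phi_n)$ have eigenvalues $\pm\sigma_0$. Hence
$$
\{\phi^\pm,\phi^\pm\}=0,\qquad\{\phi^+,\phi^-\}=-2\sum_{n\text{ odd}}\phi_n^2<0 .
$$
We may therefore write $p=a_+\phi^++a_-\phi^-+q$ with $\{q,\phi^\pm\}=0$, and $L$ respects this splitting. Let a prime denote the omission of the entry $n=0$. The vector $\psi=\phi^++\phi^-$ has $\{\psi,\psi\}<0$, that is, $\|\psi'\|<|\psi_0|$. The relation $\{q,\psi\}=0$ gives $|q_0|\leq\|q'\|\|\psi'\|/|\psi_0|$. Thus $\{q,q\}$ is equivalent to $\|q\|^2$.

Define $(\zeta,\zeta)$ as $|a_+|^2+|a_-|^2+\{q,q\}$ plus the squared $\ell^2$ norm of the second block. The assertions about $L$ are then clear. This norm differs from $\sum|p_n|^2$ by a Hermitian form in $a_+,a_-,p_0$, and these three functionals are pairings with smooth functions. Since $\Delta_\xi$ is diagonal and the real part of its symbol is bounded above, the assertions about $\Delta_\xi$ follow.
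\end{proof}

Fix $\sigma\in(\frac14,\sigma_0)$, and put
$$
\rho(t)=\exp(-\sigma e^{-t}),\qquad[f]_j=\sup_{t\leq t_1}\rho(t)^{-1}\|f(t)\|_{H^j(\mR/4\pi\mZ)},
$$
where $t_1$ is chosen in the next proposition. Let $D_M$ be the matrix which multiplies the third component of a vector by $M$.

\begin{proposition}\label{LinP}
There is $t_1<0$ such that, for each $M\geq1$, the following holds uniformly for $\xi$ in a complex neighborhood of $\xi_0$ which depends on $M$. For $a\in\mC$ and $[e^tF]_1<\infty$, problem (\ref{Lin}) has on $(-\infty,t_1]$ a solution $w=aw_\xi+\cR_\xi F$. It is linear in $(a,F)$ and holomorphic in $\xi$, and
\begin{equation}\label{LinE}
[w]_j+[e^tw]_{j+1}\leq C_j\big(|a|+[e^tF]_j\big),\qquad j\geq1 .
\end{equation}
Moreover, $w_{\xi_0}=D_Mw_*$, where $w_*$ does not depend on $M$ and its third component is not identically zero.
\end{proposition}

\begin{proof}
Throughout, $t_1$ is taken sufficiently negative, independently of $M$, and then $|\xi-\xi_0|$ is taken sufficiently small.

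\emph{Step 1.} Consider the scalar equation
\begin{equation}\label{Sc}
\p_tf-\Delta_\xi f+ihf=G .
\end{equation}
For $t'\leq t\leq t_1$, its evolution operator on $L^2$ has norm at most $\exp(\frac14(e^{-t'}-e^{-t}))$. Since $\sigma>\frac14$, Duhamel's formula from $-\infty$ gives the unique solution with $[f]_0<\infty$, and $[f]_0\leq C[e^tG]_0$. Differentiating in $z$, we get $[f]_j\leq C[e^tG]_j$ by induction. Next, $e^{t\Delta_\xi}$ maps $H^j$ into $H^{j+1}$ with norm at most $Ct^{-1/2}e^{-t/4}$, and $e^{-t}\rho(t)$ increases on $(-\infty,t_1]$. Treating $G-ihf$ as the source for the heat equation, we conclude that
\begin{equation}\label{ScE}
[f]_j+[e^tf]_{j+1}\leq C[e^tG]_j,\qquad j\geq0 .
\end{equation}

\emph{Step 2.} Put $\bar\xi=\xi-\xi_2e_2$. Eliminating the pressure from (\ref{Lin}) gives the Orr-Sommerfeld equation for $\zeta=\Delta_\xi w_2$:
\begin{equation}\label{OS}
\p_t\zeta-\Delta_\xi\zeta+ih\zeta-i(\p_z^2h)\Delta_\xi^{-1}\zeta=G,
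\end{equation}
where $G=-(\bar\xi\cdot\bar\xi)F_2-i(\p_z+i\xi_2)(\bar\xi\cdot F)$. With $\Pi'=1-\Pi$, this can be written as
$$
\p_t\zeta=(e^{-t}L+\Pi'\Delta_\xi\Pi')\zeta+f,\qquad f=e^{-t}E_\xi(t)\zeta+G .
$$
By Lemma \ref{Spec}, $\|E_\xi(t)\|\leq Ce^t+CM|\xi-\xi_0|$ with $C$ independent of $M$. By the same lemma, the operator in brackets generates on the range of $\Pi'$ an evolution $T(t,t')$ of norm at most $\exp(\frac14(e^{-t'}-e^{-t}))$. We solve
\begin{align*}
\zeta(t)={}&a\,e^{\sigma_0(e^{-t_1}-e^{-t})}\phi+\int_{-\infty}^tT(t,t')\Pi'f(t')\dif t'\\
&-\int_t^{t_1}e^{\sigma_0(e^{-t'}-e^{-t})}\Pi f(t')\dif t' .
\end{align*}
In the norm $[\cdot]_0$ formed with the new inner product, the two integrals are bounded by $(\sigma-\frac14)^{-1}[e^tf]_0$ and $(\sigma_0-\sigma)^{-1}[e^tf]_0$. Since $E_\xi$ is small, a Neumann series gives a solution with $[\zeta]_0\leq C(|a|+[e^tG]_0)$. Regard (\ref{OS}) as (\ref{Sc}) with source $G+i(\p_z^2h)\Delta_\xi^{-1}\zeta$. Repeated use of (\ref{ScE}) gives
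$$
[\zeta]_{j-1}+[e^t\zeta]_j\leq C\big(|a|+[e^tF]_j\big).
$$

\emph{Step 3.} Let $P_\xi f=f-f_2e_2-(\bar\xi\cdot f)\bar\xi/(\bar\xi\cdot\bar\xi)$. Define $w_2=\Delta_\xi^{-1}\zeta$ and $\bar\xi\cdot w=i(\p_z+i\xi_2)w_2$. Let $P_\xi w$ be the solution of (\ref{Sc}) with source $P_\xi(F-w_2\p_zV_M)$. Then $\nabla_\xi\cdot w=0$ and (\ref{LinE}) holds. Choose $q$ so that the residual in (\ref{Lin}) is divergence free. Its second component vanishes by (\ref{OS}), hence so does its product with $\bar\xi$. Its $P_\xi$ part vanishes by construction. Thus $w$ solves (\ref{Lin}).

All the operators used are given by convergent Duhamel and Neumann series built from $e^{t\Delta_\xi}$, so they are holomorphic in $\xi$. For $\xi=\xi_0$, equation (\ref{OS}) does not involve $M$. When also $a=1$ and $F=0$, the source for $P_\xi w$ is $-\frac M2e^{-t/4}\cos(z/2)w_2e_3$, which is not zero because $\Pi\zeta(t_1)=\phi$. This proves the last assertion.
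\end{proof}

We next transfer these waves to the field $\bar U$ of Section 3. Put
$$
\mathsf w=\re(e^{3iy_1/5}w_*),\qquad\cL W=\p_tW-\Delta_\eps W+\bP_\eps\dv_\eps(\bar U\otimes W+W\otimes\bar U).
$$

\begin{lemma}\label{Wave}
Let $b$ be admissible. For large $N$, there is a real solenoidal field $W$ on $[t_N,t_1]$ with $\<W\>_Y=0$ such that
$$
\|W(t)-bD_M\mathsf w(t)\|_{s+1}\leq C\eps\rho(t),\qquad\|\cL W(t)\|_s\leq e^{-J}.
$$
\end{lemma}

\begin{proof}
Let $\hat b$ be supported in $\{|k|\leq R\}$. We work with fields
$$
F=e^{3iy_1/5}\int\hat F(t,k,z)e^{ik\cdot x}\dif k,\qquad t\leq t_1,
$$
whose Fourier support lies in $\{|k|\leq R+1\}$. For $0\leq l\leq J$, set
$$
\|F\|_{l,j}=\max_{|\alpha|\leq l}J^{-3|\alpha|}\sup_k\,[e^t\p_k^\alpha\hat F(k)]_j .
$$
Suppose that an operator valued symbol is holomorphic and bounded by $C_0$ on all unit polydiscs centered in $\{|k|\leq R+1\}$. By Cauchy's estimates and Leibniz's rule, the corresponding multiplier has norm at most $C_0\sum_\alpha J^{-2|\alpha|}\leq2^dC_0$ in these norms. For large $N$ this applies to $\nabla_\xi$, $w_\xi$ and $\cR_\xi$ with $\xi=\xi_0+\eps k$.

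Let $\cR$ be the multiplier with symbol $\cR_{\xi_0+\eps k}$, and define $W_0$ by $\hat W_0=\hat b(k)w_{\xi_0+\eps k}$. For $|\alpha|\leq J$ we have $|\p^\alpha\hat b|\leq C(CJ^2)^{|\alpha|}$. Therefore
$$
\|\cR F\|_{l,s+1}\leq C\|F\|_{l,s},\qquad\|W_0\|_{J,s+1}\leq C .
$$
Next, let
$$
\cT F=1_{\{t\geq t_N\}}\dv_\eps\big((\bar U-V_M)\otimes F+F\otimes(\bar U-V_M)\big).
$$
This operator enlarges the support in $k$ by at most $r$. Split $\bar U-V_M$ into $\bar U-\chi_\mu V_M$ and $(\chi_\mu-1)V_M$. Multiplication by the first part is a convolution in $k$, of norm at most $C\Lambda^{-2}$ by (\ref{C1}). Multiplication by $\chi_\mu-1$ sends $\hat F$ to
$$
\int\big(\hat F(k-\mu k')-\hat F(k)\big)\hat\chi(k')\dif k',
$$
so it gains the factor $\mu$ and costs one derivative in $k$. Since $V_M=O(\Lambda)$ for $t\geq t_N$ and $\Lambda\mu J^3\leq4\Lambda^{-5}$, we get
$$
\|\cT F\|_{l-1,s}\leq C\Lambda^{-2}\|F\|_{l,s+1},\qquad 1\leq l\leq J.
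$$

Put $W_{l+1}=-\cR\cT W_l$. Since $Jr\leq1$, the supports stay in $\{|k|\leq R+1\}$ for $l\leq J$, and $\|W_l\|_{J-l,s+1}\leq C(C\Lambda^{-2})^l$. Let $W=\re\sum_{l<J}W_l$. On $[t_N,t_1]$ the equations telescope:
$$
\cL W=\re\bP_\eps\cT W_{J-1}.
$$
On that interval $\|F(t)\|_j\leq C\Lambda\rho(t)\|F\|_{0,j}$. Hence $\|\cL W\|_s\leq C\Lambda(C\Lambda^{-2})^J\leq e^{-J}$ and $\|W-\re W_0\|_{s+1}\leq C\Lambda^{-1}\rho$. Finally, $[w_{\xi_0+\eps k}-w_{\xi_0}]_{s+1}\leq C\eps$ for $|k|\leq R$, by (\ref{LinE}) and Cauchy's estimates.
\end{proof}

\subsection{Nonlinear Waves}
Since $\sigma>\frac14$, we may fix $\gamma\in(\frac12,2\sigma)$. We need a sharper form of (\ref{En}).

\begin{lemma}\label{Sharp}
Let $(\eps,V,j)$ be either $(0,V_1,s+3)$ or $(1/N,\bar U,s)$. Let $Z$ solve (\ref{Zeq}) on $[t_*,t]\subset(-\infty,0]$, with $t_*\geq t_N$ in the second case. Suppose that $Z(t_*)=0$, and that $\|Z\|_j\leq1$ and $\|\Psi\|_{j+1}\leq C_0$ on this interval. Then
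$$
\|Z(t)\|_j\leq C\int_{t_*}^te^{\gamma(e^{-t'}-e^{-t})}\|G(t')\|_j\dif t',
$$
where $C$ does not depend on $N$, $t_*$ or $t$.
\end{lemma}

\begin{proof}
For small $\kappa>0$, use on $\cH^j$ the equivalent norm $\|\cdot\|'$ in which every $\p_z$ is replaced by $\kappa\p_z$. In the energy estimate, the top order transport term vanishes because $V+\Psi+Z$ is solenoidal. For the other terms, write
$$
V=\chi_\mu e^{-t}\sin z\,e_1+V',\qquad\|V'\|_{C_b^{j+1}}\leq Ce^{-t/4},
$$
with $\chi_\mu=1$ in the first case. Terms containing $V'$, $\Psi$, a derivative of $\chi_\mu$ or three factors $Z$ are bounded by $C_\kappa e^{-t/4}\|Z\|'^2$.

Two contributions remain. The operator $\chi_\mu e^{-t}\sin z\,(\p_{y_1}+\eps\p_{x_1})$ contains no derivative in $z$, and each derivative falling on $\sin z$ brings a factor $\kappa$. So its commutators contribute at most $C\kappa e^{-t}\|Z\|'^2$, with $C$ independent of $\kappa$. In the same way, since $|Z_1Z_2|\leq\frac12|Z|^2$, the term $\chi_\mu e^{-t}\cos z\,Z_2e_1$ contributes at most $(\frac12+C\kappa)e^{-t}\|Z\|'^2$. Hence
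$$
\frac{\rm d}{{\rm d}t}\|Z\|'\leq\big((\tfrac12+C\kappa)e^{-t}+C_\kappa e^{-t/4}\big)\|Z\|'+\|G\|' .
$$
Choose $\kappa$ with $\frac12+C\kappa<\gamma$ and apply Gronwall's inequality.
\end{proof}

Continue $\mathsf w$ to all $t\in\mR$ as a solution of (\ref{NSe}) with $\eps=0$, linearized at $V_1$. It depends only on $(t,y_1,y_2)$ and has frequencies $\pm\frac35$ in $y_1$. By (\ref{LinE}) and the energy estimate, all its Sobolev norms are $O(\rho(t)e^{-t_+/4})$. Since $4\cdot\frac9{25}>1$ and $\mathsf w_3\not\equiv0$,
$$
c_*:=\int_\mR\<4|\nabla_y\mathsf w_3|^2-\mathsf w_3^2\>_Y\dif t>0 .
$$

\begin{proposition}\label{Lim}
Let $b$ be admissible. For small $\delta>0$ there is a field $Z^\delta$, defined for all $t\in\mR$, with
\begin{equation}\label{Zd}
\<Z^\delta\>_Y=0,\qquad\|Z^\delta(t)\|_{s+3}\leq C\delta^2\rho(t)^2e^{-t_+/4},
\end{equation}
where $C$ is independent of $\delta$, and with the following properties. Put $M=1/\delta$ and $\Phi^0=D_M(\delta b\mathsf w+Z^\delta)$. Then $V_M+\Phi^0$ solves (\ref{NSe}) with $\eps=0$, and as $\delta\to0$
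$$
v_\delta:=-\bP\dv\int_\mR\<Q(V_M,\Phi^0)\>_Y\dif t\longrightarrow c_*\bP(\p_3(b^2)e_3)\quad\text{in }H^s .
$$
\end{proposition}

\begin{proof}
Solve (\ref{Zeq}) with $\eps=0$, $V=V_1$, $\Psi=\delta b\mathsf w$ and $Z(t_*)=0$. Here $G=\bP_0\dv_y(\Psi\otimes\Psi)$, so $\|G\|_{s+3}\leq C\delta^2\rho^2e^{-t_+/2}$. The solution has zero average and does not depend on $y_3$. For small $\delta$, a continuity argument gives (\ref{Zd}) uniformly in $t_*$. On $t\leq0$ it uses Lemma \ref{Sharp} and $\gamma<2\sigma$. On $t\geq0$ it uses (\ref{En}) with the term $-\frac14\|Z\|_j$. Letting $t_*\to-\infty$ along a locally convergent subsequence, we obtain $Z^\delta$.

Put $\Phi=\delta b\mathsf w+Z^\delta$. For $\eps=0$ and fields independent of $y_3$, the third component is a passive scalar. So $D_M(V_1+\Phi)=V_M+\Phi^0$ is again a solution. The integral defining $v_\delta$ equals $D_MRD_M$, where
$$
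R=\int_\mR\<Q(V_1,\Phi)\>_Y\dif t .
$$
Since $\<V_1\otimes\mathsf w\>_Y=0$, we have $R=O(\delta^2)$ in $H^{s+1}$. Hence every entry of $D_MRD_M$ is $O(\delta)$, except possibly $\delta^{-2}R_{33}$.

Let $\Theta=e^{-t/4}\sin(z/2)$. Subtract the energy identities of the scalars $\Theta+\Phi_3$ and $\Theta$, and use $-\Delta_y\Theta=\Theta/4$. For each $x$ this gives
$$
\frac{\rm d}{{\rm d}t}\<2\Theta\Phi_3+\Phi_3^2\>_Y=-\<\Theta\Phi_3\>_Y-2\<|\nabla_y\Phi_3|^2\>_Y .
$$
The quantity being differentiated vanishes at $t=\pm\infty$. Therefore
$$
R_{33}=\int_\mR\<2\Theta\Phi_3+\Phi_3^2\>_Y\dif t=-\int_\mR\<4|\nabla_y\Phi_3|^2-\Phi_3^2\>_Y\dif t .
$$
By (\ref{Zd}), this equals $-c_*\delta^2b^2+O(\delta^3)$ in $H^{s+1}$, and the limit follows.
\end{proof}

\section{Density of Ancient Solutions}

Let $\cK_\tau$ be the closure of $S_\tau\cD_\tau$ in $H^s_\sigma$. By the semigroup property, $\cK_{\tau'}\subset\cK_\tau$ for $\tau'\geq\tau$. The preceding sections give an inclusion in the other direction.

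\begin{proposition}\label{Step}
For every $\tau>0$, we have $\cK_\tau\subset\cK_{(1+\theta/2)\tau}$.
\end{proposition}

\begin{proof}
Recall that $\cD_\tau$ is open and $S_\tau$ is continuous. By Proposition \ref{Pol}, Lemma \ref{Sq} and Proposition \ref{Lim}, the fields $S_\tau v_\delta$, with $b$ admissible, $\delta$ small and $v_\delta\in\cD_\tau$, are dense in $\cK_\tau$. Fix such $b$ and $\delta$, and let $M=1/\delta$. We approximate $S_\tau v_\delta$ by letting $N\to\infty$.

Let $\bar U$, $W$ and $Z^\delta$ be as in Proposition \ref{Car}, Lemma \ref{Wave} and Proposition \ref{Lim}. On $[t_N,t_1]$, put
$$
\Psi'=\bP_\eps D_MZ^\delta,\qquad\Psi=\delta W+\Psi' .
$$
Then $\|\Psi-\Phi^0\|_{s+1}\leq C\eps\rho$, and
$$
G:=\cN_\eps(\bar U+\Psi)=\bP_\eps\dv_\eps\cE+\delta\cL W+\bP_\eps G',
$$
where
$$
G'=(\p_t-\Delta_\eps)D_MZ^\delta+\dv_\eps(\bar U\otimes\Psi'+\Psi'\otimes\bar U+\Psi\otimes\Psi).
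$$
The first two terms of $G$ are $O(e^{-J})$ in $\cH^s$. Since $J\geq\Lambda^2$ and $\rho(t_N)=e^{-\sigma\Lambda}$, they are $o(\rho^2)$ uniformly on $[t_N,t_1]$.

By (\ref{C2}), (\ref{Zd}) and the equation for $Z^\delta$, we have $\|G'\|_s\leq Ce^{-t}\rho^2$. For each fixed $t$, the field $G'$ converges in $\cH^s$ to the same expression with $\eps=0$ and with $(V_M,D_MZ^\delta,\Phi^0)$ in place of $(\bar U,\Psi',\Psi)$. This limit lies in $\cH^{s+1}$ and has zero average. It is annihilated by $\bP_0$, because $V_M+\Phi^0$ solves (\ref{NSe}) with $\eps=0$ and $bD_M\mathsf w$ solves its linearization. So $\bP_\eps G'\to0$ by (\ref{Tr}). Since $\gamma<2\sigma$, dominated convergence yields
$$
\int_{t_N}^{t_1}e^{\gamma e^{-t}}\|G(t)\|_s\dif t\longrightarrow0 .
$$

Let $\bar U+\Phi^N$ be the solution of (\ref{NSe}) with $\Phi^N(t_N)=\Psi(t_N)$. Apply Lemma \ref{Sharp} to $Z=\Phi^N-\Psi$. By continuity, the solution exists on $[t_N,t_1]$ for large $N$. Since $\gamma>\frac12$, it satisfies
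$$
\|\Phi^N(t)-\Phi^0(t)\|_s\leq o(1)\big(\rho(t)+\exp(-\tfrac12e^{-t})\big)
$$
uniformly on this interval. We have $\<\Phi^N(t_N)\>_Y=0$. So (\ref{Mean}), (\ref{C1}), (\ref{C2}) and dominated convergence give
$$
N\<\Phi^N(t_1)\>_Y\longrightarrow-\bP\dv\int_{-\infty}^{t_1}\<Q(V_M,\Phi^0)\>_Y\dif t\quad\text{in }H^{s-1}.
$$

Thus Lemma \ref{Av} applies with $t_0=t_1$ and $v=v_\delta$. The field $\bar U+\Phi^N$ belongs to $\cH^s$, so (\ref{Phys}) defines a solution $u^N$ of (\ref{NS}) which starts at time $t_N/N^2=-\theta\tau$. By the lemma, it exists up to time $\tau$ and $u^N(\tau)\to S_\tau v_\delta$. Finally, $u^N(-\theta\tau/2)\in H^s_\sigma$, so $u^N(\tau)\in\cK_{(1+\theta/2)\tau}$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{Main}
Let $d\geq3$, $\nu>0$ and $s\geq0$. For every divergence free $v\in H^s(\mR^d)$ and every $\eta>0$, there is a solution $u$ of (\ref{NS}) on $(-\infty,0]\times\mR^d$ which satisfies (\ref{Res}).
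\end{theorem}

\begin{proof}
By mollifying $v$, we may assume that $s\geq d+2$ is an integer, and as before we take $\nu=1$. Since $\theta$ does not depend on $\tau$, Proposition \ref{Step} shows that $\cK_\tau=\cK_1$ for all $\tau>0$. Every $v'\in H^s_\sigma$ is the limit of $S_\tau v'\in\cK_\tau$ as $\tau\to0$. Hence $\cK_1=H^s_\sigma$, that is, $S_1$ has dense range.

We finish with the abstract Mittag-Leffler argument. Let $O_0$ be the open ball in $H^s_\sigma$ with center $v$ and radius $\eta$. By density and continuity, we can choose successively nonempty open balls $O_j$, $j\geq1$, with
$$
\overline{O_j}\subset\cD_1,\qquad S_1\overline{O_j}\subset O_{j-1},\qquad{\rm diam}\,S_lO_j\leq2^{-j}\quad(l=0,\dots,j).
$$
Pick $a_j\in O_j$. For $j'\geq j\geq l$ we have $S_{j'-l}a_{j'}\in S_{j-l}O_j$. So, for fixed $l$, the sequence $S_{j-l}a_j$ converges to some $u_l\in\overline{O_l}$. By continuity $S_1u_l=u_{l-1}$, and in particular $u_0\in O_0$. Define $u(t)=S_{t+l}u_l$ for $-l\leq t\leq0$. These definitions are consistent, and $u$ is smooth with values in $H^\infty$ by parabolic regularity.
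\end{proof}

\begin{corollary}
For $d\geq3$ and $\nu>0$, equation (\ref{NS}) has nonzero solutions in $C^\infty(\mR;H^\infty(\mR^d))$. For each integer $s\geq d+2$, their values at time zero are dense in the interior of the set of data in $H^s_\sigma$ whose solutions exist for all positive times.
\end{corollary}

\begin{proof}
The density follows from Theorem \ref{Main}. The interior in question contains a ball about the origin, by the global existence theorem for small data \cite{Ka}.
\end{proof}

We return to the setting of \cite{Zh}.

\begin{corollary}
Let $d\geq3$, $\nu>0$, $2\leq p<\infty$, and let $k\geq0$ be an integer. For a dense set of divergence free $\tilde u_0\in W^{k,p}(\mR^d)$, the backward equation (\ref{Ba}) has a smooth finite energy solution on $[0,\infty)$ with value $\tilde u_0$ at time zero. This solution satisfies (\ref{Rep}) for all $0\leq t\leq T<\infty$.
\end{corollary}

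\begin{proof}
For large $s$, the space $H^s_\sigma$ is continuously and densely embedded in the divergence free subspace of $W^{k,p}$. Take $\tilde u_t=-u(-t)$ with $u$ from Theorem \ref{Main}. On each interval $[0,T]$, this solution and its pressure are bounded together with all their derivatives. Such a solution of (\ref{Ba}) is given by (\ref{Rep}), by the representation theorem in \cite[Section 2]{Zh}.
\end{proof}

\begin{remark}
For $d=3$, the energy of a nonzero solution as in (\ref{Res}) must tend to infinity as $t\to-\infty$. Otherwise $\|\nabla u(t_j)\|_{L^2}\to0$ along some sequence $t_j\to-\infty$. Once $\|u\|_{L^2}\|\nabla u\|_{L^2}$ is small, $\|\nabla u\|_{L^2}$ is nonincreasing, and so $u=0$. Thus the energy in Theorem \ref{Main} cannot be required to be bounded uniformly in time.
\end{remark}

\begin{remark}
The assumption $d\geq3$ is needed in Proposition \ref{Lim}, where a large passive component allows small waves to produce a stress of arbitrary size. The proof does not cover the plane, bounded domains or nonzero external forces.
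\end{remark}

\end{document}
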